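\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rkk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bh}{\mathbf h}
\newcommand{\bk}{\mathbf k}
\newcommand{\be}{\mathbf e}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Dimension of complex-driven SLE]{Hausdorff Dimension and Mixed Multifractal Spectrum of Loewner Evolution Driven by Complex Brownian Motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Loewner evolution SLE$_\Sigma$ of Gwynne and Pfeffer. It is driven by a planar Brownian motion of covariance $\Sigma$, and includes SLE$_\kappa$ with complex $\kappa$. Whenever the driving function is neither real nor purely imaginary, we determine:
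\begin{itemize}
\item[(1)] The almost sure Hausdorff dimension of the hull and of its trace. This is the counterpart of Beffara's theorem. The answer is given by a periodic eigenvalue problem, which we solve in closed form on an algebraic curve of covariances, and asymptotically for weak and for strong noise.
\item[(2)] The almost sure mixed spectrum of scaling and rotation at the points hit by the hull.
\end{itemize}
The proofs rest on complex generalized moments, in the sense of Duplantier, Han, Nguyen and Zinsmeister. An area inequality takes the place of the usual two-point estimate.
\end{abstract}
\maketitle

\section{Introduction}
{\sl ``La math\'ematique est l'art de donner le m\^eme nom \`a des choses diff\'erentes.'' [Mathematics is the art of giving the same name to different things] (Henri Poincar\'e, \emph{Science et m\'ethode}, 1908).}\\

One of the first questions raised about Schramm's SLE$_\kappa$ curves \cite{Sch} was that of their dimension. Rohde and Schramm \cite{RS} bounded it by $\min(2,1+\kappa/8)$, and Beffara \cite{Bef} proved that this bound is the true value. Complex parameters have since entered the theory in two ways:
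\begin{enumerate}
\item The \emph{exponents} can be complex. Complex powers of the derivative of a Loewner map record rotation as well as scaling \cite{DB}. Duplantier, Han, Nguyen and Zinsmeister \cite{DHNZ} approach a real problem, the spectrum of SLE with a drift, through the moments $\E|f'(z)^p/f(z)^q|$ of \cite{DHLZ} with complex $p,q$. They also obtain exact values by closing a recursion between Fourier modes, following Loutsenko and Yermolayeva (see, e.g., \cite{LY}).
\item The \emph{driving function} can be complex. Rohde and Schramm began to study SLE$_\kappa$ with $\kappa\in\CC$ in unpublished work from 2006 (see \cite{GP}). Deterministic complex driving functions appear in \cite{Tran,LU}. Gwynne and Pfeffer \cite{GP} introduced SLE$_\Sigma$, driven by an arbitrary planar Brownian motion, a model which contains both the forward and the reverse SLE flows.
\end{enumerate}
The phase diagram of \cite{GP} describes the fate of a Lebesgue-typical point, and decides whether the hull has zero area. It leaves open the dimension of such a hull. To our knowledge, nothing beyond the trivial bounds $1$ and $2$ has been published for any driving function that is neither real nor purely imaginary.

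The methods of the real case do not carry over. The two-point estimates of \cite{Bef,LW}, and the almost sure spectra of \cite{JVL,GMS}, concern a curve growing in a simply connected domain. Here the complement of the hull is disconnected, the hull may grow in two distant places within a short time, and no generating curve is expected \cite{GP}.

In this paper we use the first kind of complexification to solve the dimension problem for the second. The answer is Theorem \ref{th:dim}. Section 2 constructs the growth exponent $\Lambda$ of the complex generalized moments of SLE$_\Sigma$. In Section 3 we show that the convex body $\{\Lambda\le0\}$ gives the almost sure mixed spectrum, and we deduce the dimension. Section 4 turns to Fourier modes and to explicit values. For instance, independent real and imaginary parts of variances $16/5$ and $16/15$ produce a hull of dimension exactly $3/2$.

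The rest of this section gives the definitions, the main statement, and a deterministic example needed later.

\subsection{Complex-driven SLE and its dimension}
Let $U$ be a centered Brownian motion in $\CC=\R^2$, with $U_0=0$ and covariance $\Sigma=\left(\begin{smallmatrix}a&c\\c&b\end{smallmatrix}\right)$. We assume throughout that
\[
a>0,\qquad b>0,\qquad c^2\le ab .
\]
(For $b=0$ one has ordinary SLE$_a$, and for $a=0$ the hull is a segment.) Put
\[
\kappa:=a-b+2ic,\qquad \sigma:=a+b,\qquad D(\theta):=\tfrac14\left(\sigma-\Re(\kappa e^{-2i\theta})\right),
\]
so that $\langle U,U\rangle_t=\kappa t$ and $\langle U,\bar U\rangle_t=\sigma t$. The rank one case $\sigma=|\kappa|$ is SLE$_\kappa$ with $\kappa\in\CC\setminus\R$.

For $z\ne0$, let $f_t(z)$ solve
\begin{equation}\label{loewner}
df_t(z)=\frac{2\,dt}{f_t(z)}-dU_t,\qquad f_0(z)=z,
\end{equation}
on its maximal interval $[0,T_z)$, and set $T_0=0$. The \emph{(left) hull} and its \emph{trace} are
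\[
L_t:=\{z:T_z\le t\},\qquad \Gamma_t:=\overline{\bigcup_{t'\le t}\partial L_{t'}} .
\]
For a real driving function, $\Gamma_t$ would be the SLE curve together with its mirror image.

We use the following facts from \cite[Sections 1--2]{GP}. The set $L_t$ is compact. The map $f_t$ is holomorphic and injective on $\CC\setminus L_t$, and omits $0$. If $T_z<\infty$, then $f_t(z)\to0$ as $t\uparrow T_z$. The driving function $rU_{t/r^2}$ generates the maps $rf_{t/r^2}(z/r)$. It is also proved in \cite{GP} that either $T_z=\infty$ a.s.\ for each $z\neq0$, or $T_z<\infty$ a.s.\ for each $z$. We call the first alternative the \emph{null-area case}. It contains the thin phase of \cite{GP}.

\begin{theo}\label{th:dim}
There is a largest real number $p=p_*$ for which the equation
\begin{equation}\label{ode}
Du''+\big((1+p)D'-2\sin2\theta\big)u'+\frac p4\big(\sigma p+(p+2)D''-16\cos2\theta\big)u=0
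\end{equation}
has a smooth, positive, $\pi$-periodic solution, and $0\le p_*<1$. Almost surely, for all $t>0$, the Hausdorff and Minkowski dimensions of $\Gamma_t$ are both equal to
\[
d(\Sigma):=2-p_* .
\]
In the null-area case, $L_t=\Gamma_t$ and $1<d(\Sigma)<2$. In the other case, $L_t$ has positive area for all $t>0$.
\end{theo}

\subsection{Complex generalized moments and spiral points}
Take logarithms continuous in $t$, starting from their principal values, and define
\[
Z_t(z):=\Big(\log\frac{f_t'(z)}{f_t(z)},\ \log|f_t(z)|\Big)\in\CC\times\R,\qquad \xi_t(z):=\log\Big|\frac{f_t'(z)}{f_t(z)}\Big| .
\]
We pair elements of $\CC\times\R$ by $\langle(p,x),(\zeta,\rho)\rangle:=\Re(p\zeta)+x\rho$. For $\bh=(p,x)$, let
\begin{equation}\label{W}
W_t(z):=e^{\langle\bh,Z_t(z)\rangle}=\left|\frac{f_t'(z)^p}{f_t(z)^q}\right|,\qquad q:=p-x .
\end{equation}
This is the observable of \cite{DHNZ}, with complex $p,q$ and real $p-q$.

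For $\alpha,\omega\in\R$, let $\mathcal S(\alpha,\omega)$ be the set of $z\neq0$ such that, as $t\uparrow T_z$,
\begin{equation}\label{S}
\xi_t(z)\to+\infty,\qquad Z_t(z)/\xi_t(z)\to\be:=(1+i\omega,-\alpha).
\end{equation}
Informally, $z-f_t/f_t'$ is Newton's approximation to the point where the hull is growing. At a point of $\mathcal S(\alpha,\omega)$, it approaches $z$ along a logarithmic spiral of rate $\omega$. The number $\alpha$ plays the role of the harmonic measure exponent at the tip \cite{JVL}.

\subsection{Left-right duality}
The \emph{right hull} $R_t$ is the complement of the range of $f_t$. For fixed $t$, the set $iR_t$ has the law of the left hull with parameters $(-\kappa,\sigma)$ \cite{GP}. Theorem \ref{th:dim} therefore also gives the almost sure dimension of $R_t$.

\subsection{Rays and logarithmic spirals}\label{sec:ray}
Since $a,b>0$, the range of $\Sigma$ contains a line $e^{i\theta_*}\R$ with $\sin2\theta_*\neq0$. Fix such a $\theta_*$. For $\theta\notin\theta_*+\pi\mathbb Z$, put
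\[
k=k(\theta):=-2\,\frac{\sin(\theta+\theta_*)}{\sin(\theta-\theta_*)},\qquad \dot U_t:=\frac{2e^{-i\theta}-ke^{i\theta}}{\sqrt{1+2kt}} .
\]
This deterministic driving function stays on $e^{i\theta_*}\R$, and it gives $f_t(e^{i\theta})=e^{i\theta}\sqrt{1+2kt}$. In terms of $s=\int_0^t|f|^{-2}$,
\begin{equation}\label{ray}
\log f=i\theta+ks,\qquad \log f'=-2e^{-2i\theta}s .
\end{equation}
Thus $f$ stays on a ray, while $f/f'$ describes a logarithmic spiral. Square-root driving functions of this type are studied in \cite{KNK,LU}.

Any starting point can be steered onto the line $e^{i\theta}\R$ in an arbitrarily short time. If $f\notin e^{i\theta_*}\R$, move $U$ quickly along $e^{i\theta_*}\R$. If $f\in e^{i\theta_*}\R$, first keep $U$ constant for a moment. Then $f$ leaves that line, because $\sin2\theta_*\ne0$.

The law of the Brownian motion $U$ charges every uniform neighbourhood of these driving functions. Moreover, solutions of \eqref{loewner} depend continuously on $(z,U)$ while they stay away from $0$.

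\section{Complex generalized moments of SLE$_\Sigma$}
\subsection{Intrinsic time}
We use the time change of \cite{GP}. Let
\[
s_t(z):=\int_0^t\frac{dt'}{|f_{t'}(z)|^2},\qquad \theta_t(z):=\arg f_t(z).
\]
By It\^o's formula,
\begin{equation}\label{ito}
d\log f=\Big(2-\frac\kappa2\Big)e^{-2i\theta}ds-e^{-i\theta}\frac{dU}{|f|},\qquad d\log f'=-2e^{-2i\theta}ds .
\end{equation}
Fix $z$. On the event that $s_t$ stays bounded as $t\uparrow T_z$, the process $\log f$ a.s.\ has a finite limit. This is impossible whether $T_z$ is finite or not. Hence $s_t\to\infty$ a.s.

A hat will denote a process parametrized by $s$. In that clock, $\int dU/|f|$ is a Brownian motion of covariance $\Sigma$. So $\widehat\theta$ is a diffusion on $\T:=\R/\pi\mathbb Z$, with generator
\[
u\mapsto Du''+(D'-2\sin2\theta)u' .
\]
Given the past, the law of the future increments of $\widehat Z$ depends only on $\widehat\theta_s\in\T$. The coefficients in \eqref{ito} are bounded, so
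\begin{equation}\label{expmom}
\sup_{z\ne0}\ \E\exp\Big(C\sup_{s\le1}|\widehat Z_s-Z_0|\Big)<\infty\qquad\text{for every }C .
\end{equation}

\subsection{Derivation of the differential equation}
For smooth $G$, the drift of $|f_t'^{\,p}|\,G(f_t)$ is $|f_t'^{\,p}|\,(\mathcal L_pG)(f_t)\,dt$, where
\begin{equation}\label{L}
\mathcal L_p:=\frac\kappa2\partial^2+\sigma\partial\bar\partial+\frac{\bar\kappa}2\bar\partial^2+\frac2z\partial+\frac2{\bar z}\bar\partial-\frac p{z^2}-\frac{\bar p}{\bar z^2}.
\end{equation}
By homogeneity, the identity
\[
\mathcal L_p\big[|z^{-q}|\,u(\arg z)\big]=|z^{-q-2}|\,(\mathcal P_\bh u)(\arg z)
\]
defines an operator $\mathcal P_\bh$ on $\T$. For real $p$, it reads
\begin{equation}\label{P}
\begin{split}
\mathcal P_\bh u={}&Du''+\big((1+q)D'-2\sin2\theta\big)u'\\
&+\Big(\frac{\sigma q^2}4+\frac{q(q+2)}4D''-2(p+q)\cos2\theta\Big)u .
\end{split}
\end{equation}
In particular, \eqref{ode} is the equation $\mathcal P_{(p,0)}u=0$. For complex $p$, the coefficient of $u'$ becomes $(1+\Re q)D'+2(\Im q)D-2\sin2\theta$, and that of $u$ is another real trigonometric polynomial.

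If $\det\Sigma>0$, then $D>0$ and $\mathcal P_\bh$ is elliptic. Otherwise $D=\frac\sigma2\sin^2(\theta-\theta_*)$. At $\theta_*$, the coefficient of $u'$ is then $-2\sin2\theta_*\neq0$, so the bracket of the drift with $\sin(\theta-\theta_*)\partial_\theta$ does not vanish there. H\"ormander's theorem \cite{Hor} thus applies in all cases: $\mathcal P_\bh$ plus any constant is hypoelliptic, and $\widehat\theta$ has a smooth transition density.

\subsection{The principal eigenvalue}
The next statement is the Perron--Frobenius theory of Markov additive processes (cf.\ \cite{NN}) in our setting.

\begin{prop}\label{pf}
For each $\bh\in\CC\times\R$, there is a unique real $\Lambda(\bh)$ such that $\mathcal P_\bh u=\Lambda(\bh)u$ has a smooth positive solution $u_\bh$ on $\T$. The process
\begin{equation}\label{M}
M_t(z):=e^{-\Lambda(\bh)s_t(z)}\,W_t(z)\,u_\bh(\theta_t(z))
\end{equation}
is a local martingale on $[0,T_z)$, and $\widehat M$ is a martingale. Moreover,
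\begin{equation}\label{growth}
\E\,\widehat W_s\asymp W_0\,e^{s\Lambda(\bh)},
\end{equation}
uniformly in $z$ and $s$, and locally uniformly in $\bh$. The function $\Lambda$ is convex and real analytic, with $\Lambda(0)=0$.
\end{prop}

\begin{proof}
Define a semigroup on $C(\T)$ by
\[
P^\bh_su(\theta):=\E\big[(\widehat W_s/W_0)\,u(\widehat\theta_s)\big],\qquad z=e^{i\theta}.
\]
The operator $P_\varepsilon^0$ has a smooth kernel, hence is compact. By \eqref{ito} and \eqref{expmom}, $\|P^\bh_\varepsilon-P^0_\varepsilon\|\to0$ as $\varepsilon\to0$. Therefore $P_1^\bh=\lim P^0_\varepsilon P^\bh_{1-\varepsilon}$ is compact.

By Section \ref{sec:ray}, the law of $\widehat\theta_1$ has full support for every starting point. So $P_1^\bh$ maps nonzero nonnegative functions to strictly positive ones. By the Krein--Rutman theorem \cite[Theorem 19.3]{Dei}, its spectral radius $e^{\Lambda(\bh)}$ is an algebraically simple eigenvalue with a positive eigenfunction $u_\bh$, and all other eigenvalues have smaller modulus.

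Since $P^\bh_s$ commutes with $P^\bh_1$, we get $P^\bh_su_\bh=e^{s\Lambda(\bh)}u_\bh$. This is the martingale property of $\widehat M$. It gives $\mathcal P_\bh u_\bh=\Lambda(\bh) u_\bh$ in the sense of distributions. Thus $u_\bh$ is smooth, and It\^o's formula applies to $M$.

By \eqref{expmom}, $\bh\mapsto P_1^\bh$ is real analytic in operator norm. The simple eigenvalue and its normalized eigenfunction are therefore analytic in $\bh$ \cite[Chapter VII]{Kato}. This yields \eqref{growth}, and convexity follows from H\"older's inequality. Finally, any smooth positive eigenfunction gives a martingale, by \eqref{expmom}. It therefore gives \eqref{growth} with its own eigenvalue, which proves uniqueness.
\end{proof}

Taking $\bh=0$, we see that $\widehat\theta$ has a unique stationary law $\nu$. It has a smooth density, and $P^0_su\to\int u\,d\nu$ uniformly and exponentially fast. By first-order perturbation, the gradient of $\Lambda$ at $0$ is the stationary drift of $\widehat Z$. In particular,
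\begin{equation}\label{lambda}
\partial_x\Lambda(0,0)=\lambda:=\int\Re\Big[\Big(2-\frac\kappa2\Big)e^{-2i\theta}\Big]\,\nu(d\theta).
\end{equation}
This is the integral (I) of \cite{GP}, where it is proved that the null-area case occurs if and only if $\lambda\ge0$.

\subsection{The convex body $\{\Lambda\le0\}$}
\begin{prop}\label{body}
The set $K:=\{\bh:\Lambda(\bh)\le0\}$ is compact and convex. One has $\Lambda(2,2)=0$, and $\Lambda(y,y)<0$ for $0<y<2$.
\end{prop}

\begin{proof}
The set $K$ is closed, convex and contains $0$. If it were unbounded, it would contain a ray $\{n\bh:n\ge0\}$ with $\bh=(p,x)\neq0$. Along the solution \eqref{ray}, $\langle\bh,Z\rangle$ grows in $s$ at the rate
\[
g(\theta)=-2\Re(pe^{-2i\theta})+(x-\Re p)\,k(\theta).
\]
If $x\ne\Re p$, then $g$ is unbounded above near $\theta_*$. If $x=\Re p$, then $p\neq0$, and $g$ is again positive somewhere. Fix $\theta\neq\theta_*$ in $\T$ with $g(\theta)>0$, and a small closed arc $I$ centered at $\theta$.

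From any angle in $I$, we can steer to $\theta$ with only a small change of $Z$, and then follow \eqref{ray}. By Section \ref{sec:ray} and the compactness of $I$, the event
\[
\widehat\theta_1\in I,\qquad\langle\bh,\widehat Z_1-Z_0\rangle\ge g(\theta)/2
\]
has probability at least some $c_0>0$, for all starting angles in $I$. The Markov property and \eqref{growth} give $\Lambda(n\bh)\ge ng(\theta)/2+\log c_0$. This is a contradiction for large $n$.

For $\bh=(2,2)$ we have $q=0$, and \eqref{P} becomes $\mathcal P_\bh u=(Du'-2u\sin2\theta)'$. Integrating the eigenvalue equation over $\T$ gives $\Lambda(2,2)=0$. The convex analytic function $y\mapsto\Lambda(y,y)$ thus vanishes at $0$ and $2$. It is not identically zero, since $K$ is bounded. Hence it is negative in between.
\end{proof}

It follows that the number $p_*$ of Theorem \ref{th:dim} exists, and that
\begin{equation}\label{pstar}
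p_*=\max\{p\in\R:(p,0)\in K\}\ge0 .
\end{equation}
The convex analytic function $p\mapsto\Lambda(p,0)$ has no real zeros other than $0$ and $p_*$. It is negative on $(0,p_*)$.

\subsection{A complex martingale}
\begin{prop}\label{strict}
One has $p_*<1$. In the null-area case, $p_*>0$.
\end{prop}

\begin{proof}
By Proposition \ref{body}, the derivative of $\Lambda$ at $0$ in the direction $(1,1)$ is negative. If $\lambda\ge0$, then by \eqref{lambda} so is the derivative in the direction $(1,0)$. Hence $p_*>0$.

It remains to prove that $\Lambda(1,0)>0$. Choose $\zeta\in\CC\setminus\{0\}$ such that
\[
g(\theta):=\Re\big[\zeta(2-\kappa/2)e^{-2i\theta}\big]
\]
has $\nu$-mean zero. The function $\psi:=\int_0^\infty P_s^0g\,ds$ solves $\mathcal P_0\psi=-g$, and is therefore smooth. The multivalued function $G(z):=\Re(\zeta\log z)+\psi(\arg z)$ satisfies $\mathcal L_0G=0$. Differentiation gives $(\mathcal L_0-2z^{-2})\partial G=0$, where
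\[
\partial G=\frac{v(\arg z)}z,\qquad v:=\frac{\zeta-i\psi'}2 .
\]
The function $v$ is $\pi$-periodic. It is not identically zero, since its Lebesgue mean is $\zeta/2$. By It\^o's formula and \eqref{expmom},
\[
N_t:=\frac{f_t'}{f_t}\,v(\theta_t)
\]
is a complex martingale in intrinsic time.

Suppose that $\Lambda(1,0)\le0$. Write $u=u_{(1,0)}$ and $m=\max|v|/u$, and start from an angle where this maximum is attained. Then
\[
|N_0|\le\E|\widehat N_1|\le m\,\E\big[e^{\widehat\xi_1}u(\widehat\theta_1)\big]\le m\,e^{\xi_0}u(\theta_0)=|N_0| .
\]
So all these inequalities are equalities. Since the law of $\widehat\theta_1$ has full support, $|v|=mu>0$ everywhere. The equalities then hold for every starting angle.

The first equality forces $\widehat N_1/N_0\ge0$ a.s. Hence $\widehat N_s$ has constant argument for $s\le1$. Now $\arg N=\arg f'+\arg v(\theta)-\theta$, and $\arg f'$ has finite variation. The quadratic variation of $\arg N$ can therefore vanish only if $(\arg v)'=1$ on $\{D>0\}$, hence everywhere. This gives $\arg v(\theta+\pi)=\arg v(\theta)+\pi$, which contradicts the periodicity of $v$.
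\end{proof}

\section{Almost sure mixed spectrum and dimension}
\subsection{Statement}
Define
\begin{equation}\label{F}
F(\alpha,\omega):=2-\max_{\bh\in K}\langle\bh,\be\rangle=2-\max_{\Lambda(p,x)\le0}\Big\{\Re\big[(1+i\omega)p\big]-\alpha x\Big\}.
\end{equation}
Since $K$ contains $(0,0)$ and $(2,2)$,
\begin{equation}\label{Fbound}
F(\alpha,\omega)\le\min(2,2\alpha).
\end{equation}

\begin{theo}\label{th:spec}
Fix $\alpha,\omega\in\R$. If $F(\alpha,\omega)<0$, then $\mathcal S(\alpha,\omega)$ is a.s.\ empty. If $F(\alpha,\omega)\ge0$, then almost surely, for all $t>0$,
\[
\dim_H\mathcal S(\alpha,\omega)=\dim_H\big(\mathcal S(\alpha,\omega)\cap L_t\big)=F(\alpha,\omega),
\]
with the convention $\dim_H\emptyset=0$.
\end{theo}

\subsection{On the method}
The upper bound is a first moment estimate. For the lower bound, we integrate the martingales \eqref{M} over the starting point, as Lawler and Sheffield do in constructing the natural parametrization \cite{LS}. We discard the points whose trajectories are atypical, a truncation familiar from multiplicative chaos \cite{Ber}.

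The main observation is that, at any time, the mass of the points still in play within a disk has a \emph{deterministic} bound. That bound uses only the injectivity of $f_t$. Optional stopping turns it into an energy estimate, so the joint motion of two points never has to be analyzed.

\subsection{A distortion lemma}
Koebe's one-quarter theorem and the fact that $f_t$ omits $0$ give
\begin{equation}\label{koebe}
\dist(z,L_t)\le4e^{-\xi_t(z)},\qquad t<T_z .
\end{equation}
The ratio $f_t/f_t'$ already governs the phase transitions in \cite{GP}. We need a converse to \eqref{koebe} that holds for all points at once. Set
\[
J_t(z):=2\sup_{t'\le t}e^{\xi_{t'}(z)}+4\int_0^te^{\xi_{t'}(z)}\,ds_{t'}(z).
\]

\begin{lemma}\label{dist}
Let $t<T_z$ and $|w-z|<1/J_t(z)$. Then $t<T_w$, and
\begin{equation}\label{ratio}
|f_{t'}(w)/f_{t'}(z)-1|<1/2\qquad\text{for all }t'\le t .
\end{equation}
If $|w-z|\le1/(2J_t(z))$, then also $s_t(w)\ge\frac49s_t(z)$ and $|Z_t(w)-Z_t(z)|\le C$, where $C$ is an absolute constant.
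\end{lemma}

\begin{proof}
For $w\ne z$, put $V:=f'(z)/(f(w)-f(z))$. By \eqref{loewner},
\[
\dot V=-\frac{2f'(z)}{f(w)f(z)^2},\qquad |V_0|>J_t(z).
\]
Inequality \eqref{ratio} says that $|V|>2e^{\xi(z)}$. As long as it holds, $|dV|\le4e^{\xi(z)}ds(z)$. Hence $|V|$ exceeds $2\sup_{t'\le t}e^{\xi_{t'}(z)}$ by at least $|V_0|-J_t(z)>0$. By continuity, \eqref{ratio} persists up to time $t$, and $w$ is not absorbed.

The bounds on $s_t(w)$ and on $\log f_t(w)-\log f_t(z)$ follow from \eqref{ratio}. Finally, $f_t$ is univalent in $B(z,1/J_t(z))$, and $\log f_t'=-2\int_0^t f^{-2}$ is holomorphic there. Koebe's distortion theorem bounds $\log f_t'(w)-\log f_t'(z)$ on the disk of half the radius.
\end{proof}

\subsection{Proof of Theorem \ref{th:spec}: upper bound}
For $\bh$ with $\Lambda(\bh)=-\eta<0$, let
\[
W^*(w):=\sup_{t<T_w}e^{\eta s_t(w)}W_t(w).
\]
The maximal inequality for the positive martingale $\widehat M$ gives
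\begin{equation}\label{maximal}
\PP\big(W^*(w)\ge y\big)\le C\,W_0(w)/y .
\end{equation}
So for $0<\beta<1$, the measure $m(dw):=W^*(w)^\beta\,dw$ is a.s.\ locally finite on $\CC\setminus\{0\}$. Here and below, $dw$ denotes area.

We may assume that $F:=F(\alpha,\omega)<2$. Let $0<\gamma<2-F$. Since $\Lambda(1,1)<0$, convexity shows that $\{\Lambda<0\}$ is dense in $K$. We can therefore choose $\bh$ and $\beta$ as above with $\beta\langle\bh,\be\rangle>\gamma$.

Let $z\in\mathcal S(\alpha,\omega)$. There are times $t$ arbitrarily close to $T_z$ at which $\xi_t(z)$ equals its running maximum. At such a time, write $\xi=\xi_t(z)$ and $s=s_t(z)$. We have $J_t(z)\le(2+4s)e^\xi$. By \eqref{S}, we also have $W_t(z)^\beta\ge e^{\gamma\xi}$ once $t$ is close enough to $T_z$. Lemma \ref{dist} applies in the disk of radius $r:=e^{-\xi}/(4+8s)$, and gives
\[
m(B(z,r))\ge c_1\,r^2e^{\gamma\xi}e^{4\beta\eta s/9}\ge c_2\,r^{2-\gamma},
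\]
with constants $c_1,c_2>0$ independent of $t$. Thus
\[
\limsup_{r\to0}\ r^{\gamma-2}\,m(B(z,r))>0\qquad\text{for every }z\in\mathcal S(\alpha,\omega).
\]
If $F<0$, take $\gamma>2$. Local finiteness of $m$ then shows that $\mathcal S(\alpha,\omega)$ is empty. Otherwise, the density theorem for Hausdorff measures \cite[Theorem 6.9]{Mat} gives $\dim_H\mathcal S(\alpha,\omega)\le2-\gamma$. Let $\gamma\uparrow2-F$ along a sequence. \qed

\subsection{Proof of Theorem \ref{th:spec}: lower bound}
Assume that $F:=F(\alpha,\omega)>0$. Then $\alpha>0$ by \eqref{Fbound}. Fix $0<\gamma'<\gamma<F$.

\subsubsection{Choice of the complex exponent}
Let $\bh$ attain the maximum in \eqref{F}. It lies on $\partial K$, so $\Lambda(\bh)=0$. The gradient of $\Lambda$ at $\bh$ is nonzero, because $\Lambda$ is convex and takes negative values. By Lagrange's condition, there is $v>0$ such that
\begin{equation}\label{lagrange}
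\Lambda(\bh+\bk)=v\langle\bk,\be\rangle+O(|\bk|^2)\quad(|\bk|\le1),\qquad\langle\bh,\be\rangle=2-F .
\end{equation}
Let $M_t=W_t\,u_\bh(\theta_t)$ be the associated local martingale.

\subsubsection{Typical trajectories}
Let $Q:=[1,2]+i[1,2]$, and let $H>0$ be a large constant to be fixed shortly. For $z\in Q$, put
\[
\Delta_t(z):=|Z_t-Z_0-vs_t\be|-s_t^{3/4}.
\]
Let $\tau_n(z)$ be the first time at which $s_t=n$ or $\Delta_t=H+1$. Until that time,
\begin{equation}\label{tube}
|Z_t-vs_t\be|\le C+s_t^{3/4},\qquad\text{and hence}\qquad|f_t|\le Ce^{-\alpha vs_t/2}.
\end{equation}
Since $dt=|f|^2ds$, we have $\tau_n(z)\le t_0$ for a deterministic $t_0$ independent of $n$ and $z$. Also $\tau_n(z)<T_z$, because $|f_t|$ is bounded below until $\tau_n(z)$. For each $n$, the process $M_{t\wedge\tau_n(z)}(z)$ is a bounded martingale in the filtration $(\mathcal F_t)$ of $U$. Denote its terminal value by $Y_n(z)$.

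Let $G_n$ be the set of $z\in Q$ whose clock reaches $n$ with $\Delta\le H$ throughout. These sets decrease. They are also compact. Indeed, the trajectories of the points of $G_n$ stay uniformly away from $0$ and $\infty$ up to intrinsic time $n$. Continuous dependence on the initial point then shows that limits of such points belong to $G_n$. By \eqref{tube},
\begin{equation}\label{incl}
\bigcap_nG_n\subset\mathcal S(\alpha,\omega)\cap L_{t_0}.
\end{equation}

Let $\bk$ be one of the six vectors of length $(j+1)^{-1/2}$ on the coordinate axes of $\CC\times\R$. The Markov property at intrinsic time $j$, together with \eqref{expmom}, \eqref{growth} and \eqref{lagrange}, gives
\[
\E\Big[\widehat M_{j+1}\sup_{j\le s\le j+1}e^{\langle\bk,\widehat Z_s-Z_0-vs\be\rangle}\Big]\le CM_0\,e^{j(\Lambda(\bh+\bk)-v\langle\bk,\be\rangle)}\le C'M_0,
\]
where $C'$ does not depend on $H$. By the martingale property and Chebyshev's inequality,
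\begin{align*}
\E\big[\widehat M_n;\,z\notin G_n\big]&\le\sum_{j<n}\E\Big[\widehat M_{j+1};\ \sup_{[j,j+1]}\widehat\Delta>H\Big]\\
&\le6C'M_0\sum_{j\ge0}\exp\Big(-\frac{H+j^{3/4}}{\sqrt{3(j+1)}}\Big).
\end{align*}
Fix $H$ so large that the last expression is at most $M_0/2$. On $G_n$ we have $Y_n=\widehat M_n$. Hence the random measures $\mu_n(dz):=\mathbf 1_{G_n}(z)Y_n(z)\,dz$ satisfy
\begin{equation}\label{first}
\E\mu_n(Q)\ge\frac12\int_QM_0(z)\,dz=:m_0>0 .
\end{equation}

\subsubsection{The area inequality}
\begin{lemma}\label{area}
There is a deterministic $C$ such that, for all $n$, all $t$ and every disk $B$ of radius $r$,
\[
\int_{B\cap Q}\mathbf 1_{\{t\le\tau_n(w)\}}\,M_t(w)\,dw\le Cr^\gamma .
\]
\end{lemma}

\begin{proof}
Let $A:=\{w\in B\cap Q:t\le\tau_n(w)\}$. This is a subset of $\CC\setminus L_t$. For $w\in A$ and $s=s_t(w)$, \eqref{tube} and \eqref{lagrange} give
\[
\log M_t=(2-F)vs,\qquad\xi_t=vs,\qquad\log|f_t|=-\alpha vs,
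\]
each up to an error at most $C(1+s^{3/4})$. Choose $\varepsilon>0$ with $\varepsilon\alpha<F-\gamma$. Then on $A$,
\[
M_t\le C\,|f_t'/f_t|^{2-\gamma}\,|f_t|^\varepsilon,\qquad|f_t|\le C .
\]
Put $\varepsilon':=2\varepsilon/(2-\gamma)$. We apply H\"older's inequality, and then change variables by the injective map $f_t$:
\begin{align*}
\int_AM_t\,dw&\le C\,|A|^{\gamma/2}\Big(\int_A|f_t'|^2\,|f_t|^{\varepsilon'-2}\,dw\Big)^{1-\gamma/2}\\
&\le Cr^\gamma\Big(\int_{|\zeta|\le C}|\zeta|^{\varepsilon'-2}\,d\zeta\Big)^{1-\gamma/2}.
\end{align*}
The last integral is finite.
\end{proof}

\subsubsection{The energy estimate}
Fix $z,w\in Q$. The variable $Y_n(z)$ and the event $\{\tau_n(z)\le\tau_n(w)\}$ are measurable with respect to $\mathcal F_{\tau_n(z)}$. By optional stopping,
\[
\E\big[Y_n(z)Y_n(w);\,\tau_n(z)\le\tau_n(w)\big]=\E\big[Y_n(z)\,M_{\tau_n(z)}(w);\,\tau_n(z)\le\tau_n(w)\big].
\]
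Integrate over $w\in B(z,r)\cap Q$, and apply Lemma \ref{area} pathwise with $t=\tau_n(z)$. The result is at most $Cr^\gamma\,\E Y_n(z)=Cr^\gamma M_0(z)$. Now integrate over $z$, and use the symmetry between $z$ and $w$. We obtain
\[
\E\,(\mu_n\otimes\mu_n)\{|z-w|<r\}\le Cr^\gamma\qquad\text{for all }n\text{ and }r .
\]
Summing over dyadic values of $r$,
\begin{equation}\label{second}
\sup_n\E\mu_n(Q)^2<\infty,\qquad\sup_n\E\,I(\mu_n)<\infty,\qquad I(\mu):=\iint\frac{\mu(dz)\mu(dw)}{|z-w|^{\gamma'}} .
\end{equation}

\subsubsection{Conclusion}
By \eqref{first}, \eqref{second} and the Paley--Zygmund and Markov inequalities, there is $C_1$ such that the events
\[
\mathcal E_n:=\{m_0/2\le\mu_n(Q)\le C_1,\ I(\mu_n)\le C_1\}
\]
have probabilities bounded below. So $\mathcal E:=\limsup\mathcal E_n\in\mathcal F_{t_0}$ has positive probability. On $\mathcal E$, a subsequence of $(\mu_n)$ converges weakly to a nonzero measure of finite energy, carried by $\bigcap_nG_n$. Frostman's criterion \cite[Chapter 8]{Mat} and \eqref{incl} give
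\[
\dim_H\big(\mathcal S(\alpha,\omega)\cap L_{t_0}\big)\ge\gamma'\qquad\text{on }\mathcal E .
\]

Let $\mathcal E^{(j)}\in\mathcal F_{4^{-j}t_0}$ be the same event for the driving function $2^jU_{4^{-j}t}$. It has the same probability as $\mathcal E$. By scaling, it implies the same bound with $4^{-j}t_0$ in place of $t_0$. The event $\limsup_j\mathcal E^{(j)}$ has positive probability and belongs to $\mathcal F_{0+}$. By Blumenthal's law, it is almost sure. Letting $\gamma'\uparrow F$ along a sequence ends the proof of Theorem \ref{th:spec}. \qed

\subsection{Proof of Theorem \ref{th:dim}}
The assertions on $p_*$ are \eqref{pstar} and Proposition \ref{strict}.

{\it $\bullet$ Lower bound.} By \eqref{koebe}, $\mathcal S(\alpha,\omega)\cap L_t\subset\Gamma_t$. Since $K$ is compact and convex, the minimax theorem gives
\[
\sup_{\alpha,\omega}F(\alpha,\omega)=2-\max_{(p,x)\in K}\ \inf_{\alpha,\omega}\big(\Re p-\omega\Im p-\alpha x\big)=2-p_* .
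\]
Indeed, the infimum is $-\infty$ unless $\Im p=x=0$. Apply Theorem \ref{th:spec} along a maximizing sequence. Almost surely, $\dim_H\Gamma_t\ge2-p_*$ for all $t>0$.

{\it $\bullet$ Upper bound.} We may assume that $p_*>0$. Let $J(z):=\sup_{t<T_z}J_t(z)$. By \eqref{ratio}, $T_w=T_z$ for all $w$ in the open disk $B(z,1/J(z))$. This disk therefore meets no $\partial L_t$, and $\dist(z,\Gamma_t)\ge1/J(z)$ for all $t$.

Take $\bh=(p,0)$ with $0<p<p_*$, so that $\eta=-\Lambda(\bh)>0$. Then $e^{p\xi_t}\le W^*e^{-\eta s_t}$, whence $J\le C(W^*)^{1/p}$. By \eqref{maximal},
\[
\PP\big(\dist(z,\Gamma_t)<r\text{ for some }t\big)\le C(r/|z|)^p .
\]
Integrate over $z$ in a fixed disk, and apply Markov's inequality and the Borel--Cantelli lemma along $r=2^{-n}$. Inside that disk, the $r$-neighbourhood of $\bigcup_t\Gamma_t$ a.s.\ has area at most $r^{p-o(1)}$. Each $\Gamma_t$ is bounded, so its upper Minkowski dimension is at most $2-p$. Let $p\uparrow p_*$.

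{\it $\bullet$ The hull.} In the null-area case, Fubini's theorem shows that a.s.\ every $L_t$ has zero area. Then $L_t=\partial L_t\subset\Gamma_t\subset L_t$. In the other case, the probability that $L_t$ has positive area is positive, and it does not depend on $t$ by scaling. These events decrease as $t\downarrow0$, so Blumenthal's law shows that their intersection is almost sure. \qed

\section{Fourier modes and special covariances}
For real $p$, applying \eqref{L} to $z^{k-p/2}\bar z^{-k-p/2}$ gives
\begin{equation}\label{modes}
\mathcal P_{(p,0)}e^{2ik\theta}=A_k\,e^{2i(k-1)\theta}+\sigma\Big(\frac{p^2}4-k^2\Big)e^{2ik\theta}+\overline{A_{-k}}\,e^{2i(k+1)\theta},
\end{equation}
where
\[
A_k:=\frac\kappa8(2k-p)(2k-p-2)+2(k-p).
\]
For $u=\sum_k u_ke^{2ik\theta}$, equation \eqref{ode} is thus a three-term recursion,\begin{equation}\label{rec}
A_{k+1}u_{k+1}+\sigma\Big(\frac{p^2}4-k^2\Big)u_k+\overline{A_{1-k}}\,u_{k-1}=0,\qquad k\in\mathbb Z .
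\end{equation}

\subsection{The null-area region}
For $c=0$, the null-area case is $\kappa\le4$ \cite{GP}. For $c\neq0$, no explicit criterion is given there. The recursion yields a sufficient one.

\begin{prop}\label{thin}
Write $\kappa=\kappa_1+i\kappa_2$. If $\sigma(4-\kappa_1)\ge|\kappa_1|\,|4-\kappa|$, we are in the null-area case. This holds in particular whenever $\Re\kappa\le2$.
\end{prop}

\begin{proof}
The moments $m_k:=\int e^{2ik\theta}d\nu$ decay faster than any power of $k$. Stationarity and \eqref{modes} with $p=0$ give
\[
(\kappa(k-1)+4)\,m_{k-1}+(\bar\kappa(k+1)-4)\,m_{k+1}=2\sigma k\,m_k,\qquad k\ge1 .
\]
Multiply by $(4-\kappa_1-ik\kappa_2)\,\overline{m_k}$, take real parts, and sum over $k\ge1$. Since $2\lambda=\Re[(4-\kappa)\overline{m_1}]$, we get
\[
8\lambda+\sum_{k\ge2}(2k-1)\,\Re\big[\kappa_1(4-\kappa)\,m_{k-1}\overline{m_k}\big]=\sigma(4-\kappa_1)\sum_{k\ge1}2k|m_k|^2 .
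\]
The inequality $2|m_{k-1}m_k|\le|m_{k-1}|^2+|m_k|^2$ shows that
\[
\sum_{k\ge2}(2k-1)|m_{k-1}m_k|\le\sum_{k\ge1}2k|m_k|^2 .
\]
Hence $\lambda\ge0$ under the stated condition. Finally, if $\kappa_1\le2$, then $|\kappa_1|\le4-\kappa_1$. This gives $|\kappa_1||4-\kappa|\le(4-\kappa_1)|\kappa|\le(4-\kappa_1)\sigma$.
\end{proof}

Since duality changes $\kappa$ into $-\kappa$, we deduce the following.

\begin{cor}
For every $\Sigma$ and each $t>0$, at least one of the hulls $L_t$, $R_t$ a.s.\ has dimension strictly between $1$ and $2$. Both do if $|a-b|\le2$.
\end{cor}

\subsection{Algebraic solutions}
As in \cite[Section 4]{DHNZ}, the recursion closes when an off-diagonal coefficient vanishes. We treat the first case, $A_{-1}=0$.

\begin{theo}
Let $0<p<\sqrt3-1$ and $c=0$, and suppose that
\[
a-b=\frac{16(1+p)}{(2+p)(4+p)},\qquad\Big(\frac{a+b}{a-b}\Big)^2=\frac{3(4-2p-3p^2)}{p(2-p)(1+p)^2}.
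\]
Then almost surely, $\dim_HL_t=2-p$ for all $t>0$.
\end{theo}

\begin{proof}
In the second fraction, the numerator exceeds the denominator by
\[
(2-2p-p^2)(6+2p-p^2)>0,
\]
so these equations do define $a,b>0$. Since $0<\kappa<4$, we are in the null-area case. The value of $\kappa$ gives
\[
A_{-1}=0,\qquad A_0=-\frac{6p}{4+p},\qquad A_1=\frac{4(4-2p-3p^2)}{(2+p)(4+p)} .
\]
For $u=1+2u_1\cos2\theta$, the recursion \eqref{rec} reduces to
\[
8A_1u_1+\sigma p^2=0,\qquad4A_0=\sigma(4-p^2)u_1 .
\]
These two equations are compatible exactly when $\sigma^2p^2(4-p^2)=-32A_0A_1$. This is the assumed value of $\sigma$. They then give
\[
4u_1^2=\frac{3p^3}{3p^3+4(2-2p-p^2)}<1 .
\]
Hence $u>0$ and $\Lambda(p,0)=0$. Since $p>0$, we have $p=p_*$.
\end{proof}

For $p=1/2$, one finds $a=16/5$, $b=16/15$ and $u=1-\frac13\cos2\theta$. This is the example of dimension $3/2$ announced in the introduction.

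\begin{rkk}\emph{Check against the real case.}
As $p\uparrow\sqrt3-1$, one has $b\to0$ and $\kappa\to8(2-\sqrt3)$. The dimension tends to $3-\sqrt3=1+\kappa/8$, which is Beffara's value.
\end{rkk}

\subsection{Weak and strong noise}
\begin{theo}
For fixed $\Sigma$, as $\varepsilon\downarrow0$,
\begin{equation}\label{weak}
d(\varepsilon\Sigma)=1+\frac{\varepsilon a}8+o(\varepsilon).
\end{equation}
For fixed $\kappa$ with $\Re\kappa<8$, as $\sigma\to\infty$,
\begin{equation}\label{strong}
d(\Sigma)=2-\frac{4(8-\Re\kappa)}{\sigma^2}+O(\sigma^{-4}).
\end{equation}
\end{theo}

In particular, the hull of SLE$_\kappa$ has dimension $1+(|\kappa|+\Re\kappa)/16+o(|\kappa|)$ as $\kappa\to0$ along a non-real ray.

\begin{proof}
{\it $\bullet$ Weak noise.} Let $D,\kappa,\sigma$ refer to $\Sigma$, and let $\mathcal P^\varepsilon$ be the operator $\mathcal P_{(p,0)}$ for $\varepsilon\Sigma$. We first show that $p_*\to1$.

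Fix $0<p<\beta<1$. Let $\Psi(X):=\E|X+N|^{-\beta}$, where $N$ is a centered Gaussian variable of variance $a/8$. This function is smooth, even and positive, with $|\Psi^{(j)}|\le C(1+|X|)^{-j}\Psi$ for $j=1,2$. The heat equation and homogeneity give
\[
\frac a8\Psi''+X\Psi'+\beta\Psi=0 .
\]
Take $u(\theta):=\Psi(X)$ with $X=\varepsilon^{-1/2}\cos\theta$. Since $D=a/2+O(|\cos\theta|)$,
\begin{align*}
\frac{\mathcal P^\varepsilon u}u&=4\sin^2\theta\ \frac{\frac a8\Psi''+X\Psi'}\Psi-4p\cos2\theta+O(\sqrt\varepsilon)\\
&=-4(\beta-p)\sin^2\theta-4p\cos^2\theta+O(\sqrt\varepsilon).
\end{align*}
This is negative for small $\varepsilon$. Then $\widehat Wu(\widehat\theta)$ is a supermartingale, so $\Lambda(p,0)\le0$ and $p_*\ge p$. Thus $p_*\to1$.

Now take $p=p_*$. Normalize the positive solution $u$ of $\mathcal P^\varepsilon u=0$ to be a probability density on $\T$. Integrating the equation against $\cos2\theta$ gives
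\[
\int u\sin^22\theta\,d\theta=(1-p_*)\int u\cos^22\theta\,d\theta+O(\varepsilon)\longrightarrow0 .
\]
So $u\,d\theta$ concentrates near $\{0,\pi/2\}$. On $(-\pi/8,\pi/8)$, the zeroth-order coefficient of $\mathcal P^\varepsilon$ is negative for small $\varepsilon$, so $u$ has no local maximum there. Therefore
\[
u(\theta)\le u(\theta-\pi/16)+u(\theta+\pi/16)\qquad\text{for }|\theta|\le\pi/32,
\]
and no mass can accumulate at $0$. It follows that $u\,d\theta\to\delta_{\pi/2}$, and $u_1/u_0\to-1$.

The equation $k=0$ of \eqref{rec} reads
\[
4(1-p_*)\,\Re\frac{u_1}{u_0}-\frac{\varepsilon p_*(2-p_*)}4\,\Re\frac{\kappa u_1}{u_0}+\frac{\varepsilon\sigma p_*^2}4=0 .
\]
Hence $1-p_*\sim\varepsilon(\sigma+\Re\kappa)/16=\varepsilon a/8$, which is \eqref{weak}.

{\it $\bullet$ Strong noise.} By \eqref{modes},
\[
\sigma^{-1}\mathcal P_{(p,0)}=\tfrac14(\partial_\theta^2+p^2)+\sigma^{-1}\mathcal B_p,
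\]
where $\mathcal B_p:H^2(\T)\to L^2(\T)$ is bounded, does not depend on $\sigma$, and shifts Fourier modes by $\pm1$. The simple eigenvalue $p^2/4$ of the first term continues analytically in $(p,\sigma^{-1})$ near $(0,0)$ \cite[Chapter VII]{Kato}. Its eigenfunction is close to $1$ in $H^2$, hence positive. The continued eigenvalue is therefore $\Lambda(p,0)/\sigma$.

This eigenvalue vanishes at $p=0$. It is even in $\sigma^{-1}$, because the translation $\theta\mapsto\theta+\pi/2$ changes the sign of $\mathcal B_p$. Second-order perturbation gives
\begin{align*}
\frac{\Lambda(p,0)}\sigma&=\frac{p^2}4+\frac{2\Re(A_1\overline{A_0})}{\sigma^2}+O(p\,\sigma^{-4})\\
&=p\Big(\frac p4+\frac{\Re\kappa-8+O(p)}{\sigma^2}+O(\sigma^{-4})\Big).
\end{align*}
By the implicit function theorem, the last factor has a zero at $p=4(8-\Re\kappa)\sigma^{-2}+O(\sigma^{-4})$. This zero is positive, so it is $p_*$. This proves \eqref{strong}.
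\end{proof}

\begin{rkk}\emph{What remains open.}
We have no elementary formula for $p_*$ for general $\Sigma$. The dimension of the outer boundary of $L_t$ is not determined here, nor is that of $\partial L_t$ when $L_t$ has positive area. For both sets, Theorem \ref{th:dim} gives the upper bound $d(\Sigma)$.
\end{rkk}

\end{document}
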